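# The norm of a random matrix with independent entries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to universal constants, the expected operator norm of a random matrix with independent entries of arbitrary distributions. It is comparable to the sum of the expected largest row norm, the expected largest column norm, and the expected maximum of a suitable family of independent bilinear forms with deterministic coefficients. For centered entries the same holds for all Schatten norms $S_q$, $q\ge2$, uniformly in $q$. As consequences we prove the conjectures of Latała and Świątkowski for Rademacher entries and for entries with regular moments, and we characterize the almost surely bounded infinite matrices with independent symmetric entries. We also prove the conjecture of Latała and Strzelecka on $\ell_p\to\ell_q$ norms of Rademacher matrices. The main new tool is a trace moment inequality with optimal constants.

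## 1. Introduction

**Notation.** All matrices are real. "Symmetric" refers to distributions and "self-adjoint" to matrices. We write $|x|_q$ for the $\ell_q$ norm, $|x|=|x|_2$, and $\|Z\|_p=(\mathbb E|Z|^p)^{1/p}$. A matrix $B$ has singular values $s_i(B)$, operator norm $\|B\|$, Schatten norms $\|B\|_{S_q}$ and principal submatrices $B_I$. The Euclidean norms of the rows and columns of the matrix under discussion are $r=(r_i)$ and $c=(c_j)$. We put $\operatorname{Log}x=\max(1,\log x)$. Constants $C$, and those implicit in $\lesssim$ and $\asymp$, are universal unless stated otherwise.

### 1.1. Previous results

Dirksen [3] proved two-sided Rosenthal inequalities in noncommutative $L^q$-spaces, with constants that depend on the exponents. At the operator norm endpoint, his bound for matrices with independent entries [3, Corollary 6.3] loses logarithmic factors in the dimension. He compares it with the bounds of Seginer [13] and Latała [5]. None of these is sharp for all matrices with independent entries.

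For Gaussian entries, Latała, van Handel and Youssef [7], building on [2], proved
$$\mathbb E\|X\|\asymp \mathbb E\max_i r_i+\mathbb E\max_j c_j. \tag{1.1}$$
This extends to Gaussian mixtures. It fails for Rademacher entries by an example of Seginer [13], and two-sided bounds for bounded entries were left open in [7].

For an $n\times n$ random matrix $X$ define $\sigma(X)=\max_i\|r_i\|_2+\max_j\|c_j\|_2$ and
$$D(X)=\max_{1\le k\le n}\ \min_{I\subset[n],\,\#I\le k}\ \sup_{|x|,|y|\le1}\Big\|\sum_{i,j\notin I}X_{ij}x_iy_j\Big\|_{\operatorname{Log}k}.$$
For $X=(a_{ij}\varepsilon_{ij})$ with independent random signs, Latała and Świątkowski [10] conjectured that
$$\mathbb E\|X\|\asymp\sigma(X)+D(X). \tag{1.2}$$
They also conjectured (1.2), with constants depending on $\kappa$, for *$\kappa$-regular* entries, meaning that $\|X_{ij}\|_{2p}\le\kappa\|X_{ij}\|_p$ for all $p\ge1$ [10, Conjecture 4.3]. They proved the lower bounds in both cases [10, Theorems 1.1 and 4.1].

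The best upper bounds I know of are the following.

- Latała [6] proved (1.2) for $a_{ij}\in\{0,1\}$, and up to a factor $\log\log\log n$ for general weights.
- Meller [12] proved (1.2) for symmetric $\kappa$-regular entries up to a factor $(\log\log n)^{C(\kappa)}$.

Latała and Strzelecka [9] determined the $\ell_p\to\ell_q$ norms of Gaussian matrices for $p\le2\le q$. They conjectured the analogue of (1.2) for Rademacher matrices in that range.

### 1.2. Main results

A *test family* $\mathcal F$ is a sequence of pairs $(x_l,y_l)$ of deterministic unit vectors, where the $x_l$ have pairwise disjoint supports and so do the $y_l$. Put
$$\xi_l=\langle x_l,Xy_l\rangle,\qquad \xi^{\mathcal F}=(\xi_l)_l.$$
If $X$ has independent entries, then the $\xi_l$ are independent, and each is a sum of independent real random variables.

**Theorem 1.** For every random matrix $X$ with independent entries,
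$$\mathbb E\|X\|\asymp\mathbb E\max_i r_i+\mathbb E\max_jc_j+\sup_{\mathcal F}\mathbb E\max_l|\xi_l|.$$
More generally, let $2\le q\le\infty$ and $1\le p\le q$, with $p<\infty$. If $q<\infty$, assume that the entries have mean zero. Then
$$\big(\mathbb E\|X\|_{S_q}^p\big)^{1/p}\asymp\big\||r|_q\big\|_p+\big\||c|_q\big\|_p+\sup_{\mathcal F}\big\||\xi^{\mathcal F}|_q\big\|_p. \tag{1.3}$$
The constants do not depend on $p$, $q$, the dimensions or the distributions.

For centered Gaussian entries, each $\xi_l$ is Gaussian with variance at most the largest variance in its block. Hence $\mathbb E\max_l|\xi_l|\le\mathbb E\max_{i,j}|X_{ij}|$, and we recover (1.1).

**Theorem 2.** Let $X$ be an $n\times n$ matrix with independent, symmetric, integrable entries.

(a) Put $M=\mathbb E\max_ir_i+\mathbb E\max_jc_j$ and $\widehat X_{ij}=X_{ij}\mathbf 1_{\{|X_{ij}|\le2M\}}$. Then
$$\mathbb E\|X\|\asymp M+D(\widehat X).$$

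(b) If the entries are $\kappa$-regular, then $\mathbb E\|X\|\asymp_\kappa\sigma(X)+D(X)$.

For Rademacher matrices, $M=\sigma(X)$ and $\widehat X=X$. So Theorem 2 proves both conjectures of Latała and Świątkowski.

The next theorem is the conjecture of Latała and Strzelecka. For $\alpha,\beta\in[1,2]$, with conjugate exponents $\alpha^*,\beta^*$, let
$$\|B\|_{\alpha,\beta}=\sup\{\langle x,By\rangle:|x|_\alpha\le1,\ |y|_\beta\le1\}=\|B:\ell_\beta\to\ell_{\alpha^*}\|.$$
Define $D_{\alpha,\beta}$ like $D$, with the supremum taken over $|x|_\alpha\le1$ and $|y|_\beta\le1$.

**Theorem 3.** For $\alpha,\beta\in[1,2]$ and $X=(a_{ij}\varepsilon_{ij})_{i,j\le n}$,
$$\mathbb E\|X\|_{\alpha,\beta}\asymp_{\alpha,\beta}\max_i|(a_{ij})_j|_{\beta^*}+\max_j|(a_{ij})_i|_{\alpha^*}+D_{\alpha,\beta}(X).$$

### 1.3. The two underlying inequalities

Throughout, $H$ denotes a self-adjoint $n\times n$ matrix whose entries $H_{ij}$, $i\le j$, are independent and symmetric. Put
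$$\rho_p(H)=\max_i\|r_i\|_p,\qquad R_p(H)=\sup_{|u|\le1}\|\langle u,Hu\rangle\|_p.$$

**Theorem 4.** Let $p\ge2$ be an even integer and let the entries of $H$ be in $L^p$. For every index $o$,
$$\mathbb E(H^p)_{oo}\le\sum_{k=0}^{p/2}\binom p{2k}\mathrm{Cat}_k\,\rho_p^{2k}R_p^{p-2k}\le(2\rho_p+R_p)^p,$$
where $\mathrm{Cat}_k$ is the $k$th Catalan number.

Neither coefficient in $2\rho_p+R_p$ can be lowered. Indeed, let all entries be random signs. Letting $n\to\infty$ and then $p\to\infty$ forces the coefficient $2$, by the semicircle law. If $p\to\infty$ first, both $(\mathbb E(H^p)_{oo})^{1/p}$ and $R_p$ tend to $n$ while $\rho_p=\sqrt n$. This forces the coefficient $1$.

**Theorem 5.** For every nondecreasing $\varphi:[0,\infty)\to[0,\infty)$ with $\varphi(0)=0$,
$$\mathbb E\sum_i\varphi\big(s_i(H)/C\big)\le C\Big[\sum_i\mathbb E\varphi(r_i)+\sup_{(u_l)}\sum_l\mathbb E\varphi\big(|\langle u_l,Hu_l\rangle|\big)\Big],$$
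where $(u_l)$ ranges over families of disjointly supported unit vectors.

Let $X$ be rectangular with independent symmetric entries, and consider its *dilation* $H=\begin{pmatrix}0&X\\X^T&0\end{pmatrix}$. For a unit vector $u=(x,y)$ we have $\langle u,Hu\rangle=2\langle x,Xy\rangle$ and $2|x||y|\le1$. Theorem 5 therefore gives
$$\mathbb E\sum_i\varphi\big(s_i(X)/C\big)\le C\Big[\sum_i\mathbb E\varphi(r_i)+\sum_j\mathbb E\varphi(c_j)+\sup_{\mathcal F}\sum_l\mathbb E\varphi(|\xi_l|)\Big]. \tag{1.4}$$

**Corollary 6.** Let $X$ have independent symmetric entries.

(a) For all $t>0$,
$$\mathbb P(\|X\|>Ct)\le C\Big[\mathbb P(\max_ir_i>t)+\mathbb P(\max_jc_j>t)+\sup_{\mathcal F}\mathbb P(\max_l|\xi_l|>t)\Big]\le3C\,\mathbb P(\|X\|>t).$$

(b) An infinite such matrix is almost surely bounded on $\ell_2$ if and only if both of the following hold:

- $\sup_ir_i$ and $\sup_jc_j$ are almost surely finite;
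- for each infinite test family of finitely supported vectors, $\sup_l|\xi_l|$ is almost surely finite.

Theorems 1, 2(a), 4 and 5 use only classical tools. These are the Khintchine and Lévy inequalities, symmetrization and contraction, all of which can be found in [11]. The further published results needed for Theorems 2(b) and 3 are stated where they are used.

## 2. Proof of Theorem 4

We remove a spanning tree from each closed walk. The sum over trees is controlled by the row norms. Once the tree is fixed, so is the vertex set, and the sum over the remaining steps is a moment of a quadratic form. We encode walks by their last exits, as in the BEST theorem on Eulerian circuits [1].

For an array $N=(N_{vw})$ of nonnegative integers indexed by ordered pairs, put
$$N!=\prod_{v,w}N_{vw}!,\qquad \omega(N)=\mathbb E\prod_{v,w}H_{vw}^{N_{vw}},\qquad d_v(N)=\frac12\sum_w(N_{vw}+N_{wv}).$$
By independence and symmetry, $\omega(N)\ge0$. Moreover $\omega(N)=0$ if $N_{vw}+N_{wv}$ is odd for some $v\ne w$.

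The quantity $\mathbb E(H^p)_{oo}$ is the sum of $\omega(N)$ over the closed walks of length $p$ from $o$, where $N_{vw}$ counts the steps from $v$ to $w$. We consider only walks with $\omega(N)>0$.

**Step 1: encoding a walk.** Let $V$ be the set of visited vertices. For $v\in V\setminus\{o\}$, let $\pi(v)$ be the vertex following the last visit to $v$. The last visit to $\pi(v)$ is later than the last visit to $v$. So $\pi$ is the parent map of a tree $T$ on $V$ rooted at $o$. Define
$$j_v=\tfrac12\big(N_{v\pi(v)}+N_{\pi(v)v}\big)\quad(v\ne o),\qquad j_o=1,$$
$$J_v=\sum_{w:\pi(w)=v}j_w,\qquad b_v=j_v+J_v.$$
The $j_v$ are positive integers. We call $(T,j)$ a *labelled tree* of *size* $k=\sum_vJ_v=\sum_{v\ne o}j_v$. Note that
$$\sum_{v\in V}b_v=2k+1. \tag{2.1}$$

Let $N'$ be obtained from $N$ by setting to zero the entries on edges of $T$, in both directions. Its entries sum to $p-2k$. By independence,
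$$\omega(N)=\omega(N')\prod_{v\ne o}\mathbb EH_{v\pi(v)}^{2j_v}.$$

The triple $(T,j,N')$ determines $N$. Indeed, for $v\neq o$ the walk enters and leaves the subtree rooted at $v$ equally often, and $\{v,\pi(v)\}$ is the only tree edge leaving that subtree. So $T$ and $N'$ determine $N_{v\pi(v)}-N_{\pi(v)v}$, while $j_v$ determines the sum.

A walk is determined by listing, for each vertex, the successive destinations of the steps from that vertex. For $v\ne o$ the last item of the list is $\pi(v)$; delete it. The list at each $v\in V$, including $o$, then has length $b_v+d_v(N')-1$. Counting the orderings of these lists, the number of walks with given $(T,j,N')$ is at most
$$\frac{\prod_{v\in V}\Gamma(b_v+d_v(N'))}{N'!\,\prod_{v\ne o}(N_{v\pi(v)}-1)!\,N_{\pi(v)v}!}\le\frac{\prod_{v\in V}\Gamma(b_v+d_v(N'))}{N'!\,\prod_{v\ne o}(j_v-1)!\,j_v!}.$$
Here we used that $a!\,b!\ge(j-1)!\,j!$ when $a+b=2j-1$. It follows that
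$$\mathbb E(H^p)_{oo}\le\sum_{k=0}^{p/2}\ \sum_{(T,j)\text{ of size }k}W(T,j)\,Q(T,j), \tag{2.2}$$
where
$$W(T,j)=\prod_{v\in V}\Gamma(b_v)\prod_{v\ne o}\frac{\mathbb EH_{v\pi(v)}^{2j_v}}{(j_v-1)!\,j_v!},\qquad Q(T,j)=\sum_{N'}\frac{\omega(N')}{N'!}\prod_{v\in V}\frac{\Gamma(b_v+d_v(N'))}{\Gamma(b_v)}.$$
Since all terms are nonnegative, we let $N'$ in the last sum range over *all* arrays on $V\times V$ with total $p-2k$.

**Step 2: the steps outside the tree.** Put $m=p-2k$. Let $\gamma_v$, $v\in V$, be independent Gamma variables with shapes $b_v$ and scale $1$, independent of $H$. Then $\mathbb E\gamma_v^d=\Gamma(b_v+d)/\Gamma(b_v)$ for $d\ge0$. Let $z_v=\sqrt{\gamma_v}$ on $V$ and $z_v=0$ elsewhere. The multinomial theorem gives
$$Q(T,j)=\frac{\mathbb E\langle z,Hz\rangle^m}{m!}.$$
By (2.1), $|z|^2$ is Gamma distributed with shape $2k+1$. Conditioning on $z$, we obtain
$$Q(T,j)\le R_p^m\,\frac{\mathbb E|z|^{2m}}{m!}=R_p^m\,\frac{(2k+m)!}{(2k)!\,m!}=\binom p{2k}R_p^{p-2k}. \tag{2.3}$$

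**Step 3: the trees.** We claim that for $k\le p/2$,
$$\sum_{(T,j)\text{ of size }k}W(T,j)\le\mathrm{Cat}_k\,\rho_p^{2k}. \tag{2.4}$$
Regroup the factors of $W$ as
$$W(T,j)=\prod_{v\in V}\bigg[\binom{j_v+J_v-1}{J_v}\,J_v!\prod_{w:\pi(w)=v}\frac{\mathbb EH_{vw}^{2j_w}}{j_w!}\bigg]. \tag{2.5}$$
The entries of a row are independent. So for $J\le p/2$,
$$\sum_{j_1+\dots+j_n=J}J!\prod_w\frac{\mathbb EH_{vw}^{2j_w}}{j_w!}=\mathbb Er_v^{2J}\le\rho_p^{2J}. \tag{2.6}$$

Use (2.5) to define $W$ also for labelled trees with any root $v$ and any root label $a\ge1$. Let $F_h(v,a)$ be the sum of $x^{\text{size}}\,W$ over such trees of height at most $h$ and size at most $p/2$, where $x$ is a formal variable. The series $G=\sum_k\mathrm{Cat}_k(\rho_p^2x)^k$ satisfies $G=(1-\rho_p^2xG)^{-1}$.

We show by induction on $h$ that $F_h(v,a)\le G^a$ coefficientwise. We have $F_0(v,a)=1$. For the inductive step, choose the children of the root and their labels, and drop the requirement that their subtrees be disjoint and avoid the root. By (2.6),
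$$F_{h+1}(v,a)\le\sum_{J\ge0}\binom{a+J-1}{J}(\rho_p^2xG)^J=(1-\rho_p^2xG)^{-a}=G^a.$$
Taking $v=o$, $a=1$ and $h=n$ proves (2.4).

Inserting (2.3) and (2.4) into (2.2) gives the first inequality of Theorem 4. The second follows from $\mathrm{Cat}_k\le4^k$. ∎

## 3. Proof of Theorem 5

Let $\nu(B;t)$ be the number of singular values of $B$ exceeding $t$. We use the standard facts
$$\nu(A+B;s+t)\le\nu(A;s)+\nu(B;t),\qquad\nu(B;0)=\operatorname{rank}B. \tag{3.1}$$

### 3.1. From tails to moments

The first lemma is a form of the Hoffmann-Jørgensen inequality.

**Lemma 7.** Let $Y_e$ be finitely many independent symmetric real variables, let $v_e$ be vectors in a Euclidean space, and let $\lambda>0$. Put $Z=\sum_eY_ev_e$ and $\widehat Z=\sum_eY_e\mathbf 1_{\{|Y_e|\le\lambda\}}v_e$. Suppose that each summand of $\widehat Z$ has norm at most $1$. Then
$$\mathbb P(|\widehat Z|>2m)\le\big(8\,\mathbb P(|Z|>1)\big)^m,\qquad m=1,2,\dots$$
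In particular, if $p\ge32$ and $\mathbb P(|Z|>1)\le e^{-p/4}$, then $\|\widehat Z\|_p\le C$.

*Proof.* Since $2\widehat Z-Z$ has the same law as $Z$, we have $\mathbb P(|\widehat Z|>1)\le2\mathbb P(|Z|>1)$.

Stop the partial sums of $\widehat Z$ when their norm first exceeds $s\ge0$. At that time the norm is at most $s+1$. Independence and two applications of Lévy's inequality give
$$\mathbb P(|\widehat Z|>s+2)\le4\,\mathbb P(|\widehat Z|>s)\,\mathbb P(|\widehat Z|>1).$$
Iterating proves the first claim. For the second, $8e^{-p/4}\le e^{-p/8}$, so $\|\widehat Z\|_p\le\sum_{m\ge0}2(m+1)e^{-m/8}$. ∎

**Lemma 8.** Let $\widehat H_{ij}=H_{ij}\mathbf 1_{\{|H_{ij}|\le\lambda\}}$ with $\lambda\le1$. Let $p\ge32$ and $I\subset[n]$. Suppose that

- $\mathbb P(r_i>1)\le e^{-p/4}$ for all $i\in I$, and
- $\mathbb P(|\langle u,Hu\rangle|>1)\le e^{-p/4}$ for all unit vectors $u$ supported on at most $p$ indices of $I$.

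Then $\rho_p(\widehat H_I)+R_p(\widehat H_I)\le C$.

*Proof.* Lemma 7 bounds $\rho_p(\widehat H_I)$. It also bounds $\|\langle u,\widehat Hu\rangle\|_p$ for the sparse vectors $u$ in the hypothesis.

Let $x,y$ be supported in $I$. Apply Khintchine's inequality conditionally on the absolute values of the entries, and then the triangle inequality in $L^{p/2}$. This gives
$$\|\langle x,\widehat Hy\rangle\|_p\le\sqrt{2p}\,\Big\|\sum_{i,j}\widehat H_{ij}^2x_i^2y_j^2\Big\|_{p/2}^{1/2}\le\sqrt{2p}\,|x|_\infty|y|\,\rho_p(\widehat H_I).$$

Now let $u$ be any unit vector supported in $I$, and let $u'$ retain its coordinates of modulus greater than $p^{-1/2}$. There are at most $p$ of these, and
$$\langle u,\widehat Hu\rangle=\langle u',\widehat Hu'\rangle+\langle u-u',\widehat H(u+u')\rangle.$$
By the above, both terms have $L^p$ norm at most $C$. ∎

### 3.2. Counting large singular values

For a unit vector $u$ and $t>0$, let $|u|_0$ be the size of the support of $u$, and put
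$$\chi_t(u)=\min\big\{\mathbb P(|\langle u,Hu\rangle|>t)^2,\ e^{-|u|_0/2}\big\}.$$
Bounding the minimum by the geometric mean and using $xe^{-x/4}\le2$, we get
$$|u|_0\,\chi_t(u)\le2\,\mathbb P(|\langle u,Hu\rangle|>t). \tag{3.2}$$

**Proposition 9.** Suppose that numbers $\theta_i\ge0$ satisfy
$$\mathbb P(r_i>1)^4\le\theta_i\ \text{ for all }i,\qquad\chi_1(u)^2\le\max_{i\in\operatorname{supp}u}\theta_i\ \text{ for all unit vectors }u.$$
Put $\Theta=\sum_i\min(1,\theta_i)$. Then
$$\mathbb E\nu(H;C)\le\sum_i\mathbb P(r_i>1)+C\Theta.$$

*Proof.* The decomposition into blocks of doubly exponential scales used below is adapted from [7].

By a limiting argument we may assume that all $\theta_i>0$. Let $\widehat H$ be the truncation of $H$ at $\lambda=1$. The matrix $H-\widehat H$ has at most $\#\{i:r_i>1\}$ nonzero rows. By (3.1), it suffices to show that $\mathbb E\nu(\widehat H;C)\le C\Theta$.

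If $p\ge32$ and $\theta_i<e^{-p}$ on $I$, then the hypotheses of Lemma 8 hold. Indeed, for $u$ supported in $I$ with $|u|_0\le p$, we have $\chi_1(u)^2<e^{-p}\le e^{-|u|_0}$. This forces $\mathbb P(|\langle u,Hu\rangle|>1)^4<e^{-p}$. Therefore
$$\rho_p(\widehat H_I)+R_p(\widehat H_I)\le C\qquad\text{whenever }p\ge32\text{ and }\max_{i\in I}\theta_i<e^{-p}. \tag{3.3}$$

*Smoothing the weights.* Delete the rows and columns with $\theta_i\ge e^{-32}$. This is a perturbation of rank at most $C\Theta$. On the remaining indices, the matrix $S=(\mathbb E\widehat H_{ij}^2)$ is self-adjoint, and by (3.3) its row sums are at most a universal constant $K$. Put
$$\eta=\sum_{m\ge0}\Big(\frac S{2K}\Big)^m\theta.$$
Then, with vector inequalities understood coordinatewise,
$$\eta\ge\theta,\qquad\sum_i\eta_i\le2\Theta,\qquad S\eta\le2K\eta. \tag{3.4}$$

Delete also the indices with $\eta_i\ge e^{-32}$, which again costs rank at most $C\Theta$. Partition the rest into the sets
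$$E_l=\{i:e^{-2^{l+1}}\le\eta_i<e^{-2^l}\},\qquad l\ge5.$$
What remains of $\widehat H$ equals
$$\bigoplus_{l\ge5\text{ odd}}\widehat H_{E_l\cup E_{l+1}}+\bigoplus_{l\ge6\text{ even}}\widehat H_{E_l\cup E_{l+1}}-\bigoplus_{l\ge6}\widehat H_{E_l}+U+U^T. \tag{3.5}$$
Here $U$ keeps the entries $(i,j)\in E_l\times E_{l'}$ with $l'\ge l+2$. Every such pair satisfies $\eta_j<\eta_i^2$.

*The block diagonal terms.* Let $I\subset E_l\cup E_{l+1}$ and $p=2^l$. By (3.3) and Theorem 4, $\mathbb E\operatorname{tr}\widehat H_I^{\,p}\le\#I\cdot C_1^p$ for a universal $C_1$. Hence
$$\mathbb E\nu(\widehat H_I;e^4C_1)\le\#I\cdot e^{-4p}\le\sum_{i\in I}\eta_i.$$
So each of the three direct sums in (3.5) has, in expectation, at most $2\Theta$ singular values above $e^4C_1$.

*The term $U$.* Write $UU^T=\Delta+\Delta'$, where $\Delta$ is the diagonal part. Lemma 7 with $m=4$ gives $\mathbb P(\Delta_{ii}>64)\le8^4\theta_i$. Thus $\mathbb E\nu(\Delta;64)\le C\Theta$.

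The entries of $U$ are independent and centered. By (3.4),
$$\mathbb E\nu(\Delta';1)\le\mathbb E\|\Delta'\|_{S_2}^2=\sum_j\sum_{i\ne i'}\mathbb EU_{ij}^2\,\mathbb EU_{i'j}^2\le\sum_j\Big(\sum_{i:\,\eta_i>\sqrt{\eta_j}}S_{ij}\Big)^2\le\sum_j\frac{(S\eta)_j^2}{\eta_j}\le8K^2\Theta.$$
Hence $\mathbb E\nu(U;9)=\mathbb E\nu(UU^T;81)\le C\Theta$. Applying (3.1) to (3.5) finishes the proof. ∎

### 3.3. One family for all levels

We now prove Theorem 5. Let $\Phi$ be the bracket on its right side, which we may assume finite. By monotone convergence we may also assume that $\varphi$ vanishes near $0$.

For $k\in\mathbb Z$ put $t_k=\inf\{t:\varphi(t)\ge2^k\}\in(0,\infty]$. Then
$$\varphi(x/2)\le\sum_k2^k\mathbf 1_{\{x>t_k\}}\le2\varphi(x). \tag{3.6}$$
So it suffices to prove
$$\sum_{k\in\mathcal K}2^k\,\mathbb E\nu(H;Ct_k)\le C\Phi \tag{3.7}$$
for every nonempty finite set $\mathcal K$ of integers with $t_k<\infty$.

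Put $g(u)=\max_{k\in\mathcal K}2^k\chi_{t_k}(u)$. Choose unit vectors $u_1,u_2,\dots$ successively until their supports cover $[n]$. At each stage, $u_l$ is supported on the indices not yet covered, and $g(u_l)$ is at least half the supremum of $g$ over all such unit vectors. Define
$$w_i=2g(u_l)+\mathbb E\varphi(r_i)\qquad\text{for }i\in\operatorname{supp}u_l.$$

These weights have two properties. First, (3.2) gives $|u_l|_0\,g(u_l)\le2\,\mathbb E\varphi(|\langle u_l,Hu_l\rangle|)$, so
$$\sum_iw_i\le4\Phi.$$
Second, every unit vector $u$ satisfies
$$g(u)\le\max_{i\in\operatorname{supp}u}w_i.$$
To see this, take the first $u_l$ whose support meets that of $u$. The vector $u$ was available at stage $l$, so $g(u)\le2g(u_l)$.

We also have $\mathbb P(r_i>t_k)\le2^{-k}w_i$. So Proposition 9 applies to $H/t_k$ with $\theta_i=(2^{-k}w_i)^2$, and gives
$$2^k\,\mathbb E\nu(H;Ct_k)\le\sum_i2^k\,\mathbb P(r_i>t_k)+C\sum_i\min(2^k,2^{-k}w_i^2).$$
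Sum over $k\in\mathcal K$. The first term contributes at most $2\Phi$ by (3.6). The second contributes at most $C\Phi$, since $\sum_{k\in\mathbb Z}\min(2^k,2^{-k}w^2)\le4w$. This proves (3.7). ∎

## 4. Proofs of Theorem 1 and Corollary 6

We need two elementary facts about independent nonnegative variables $\zeta_l$.

**(F1)** If $\zeta_l\le1$ and $\delta:=\mathbb E\min(1,\sum_l\zeta_l)\le\frac12$, then $\sum_l\mathbb E\zeta_l\le2\delta$.

This follows from $1-\exp(-\sum_l\mathbb E\zeta_l)\le\mathbb E[1-\prod_l(1-\zeta_l)]\le\delta$.

**(F2)** If $\mathbb P(\max_l\zeta_l>t)\le\frac12$, then $\sum_l\mathbb E\zeta_l\mathbf 1_{\{\zeta_l>t\}}\le2\,\mathbb E\max_l\zeta_l$.

This follows by integrating the maximum over the disjoint events that $\zeta_l$ is the only variable exceeding $t$.

**Proof of Theorem 1.** For $q\ge2$, each of $|r|_q$, $|c|_q$ and $|\xi^{\mathcal F}|_q$ is at most $\|X\|_{S_q}$. This gives the lower bound in (1.3).

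For the upper bound, suppose first that the entries are symmetric and $q<\infty$. Normalize the right side of (1.3) to equal $\frac12$, and put $\varphi(x)=\min(x^p,x^q)$.

Let $(z_l)$ be any one of the sequences $r$, $c$ or $(|\xi_l|)$. Its terms are independent, and $\mathbb E|z|_q^p\le\frac12$. Apply (F1) to $\min(1,z_l^q)$, using $\min(1,|z|_q^q)\le|z|_q^p$. Apply (F2) to $z_l^p$ with $t=1$. Together these give $\sum_l\mathbb E\varphi(z_l)\le2$.

By (1.4), $\Psi=\sum_i\varphi(s_i(X)/C)$ therefore satisfies $\mathbb E\Psi\le6C$. Splitting the singular values at $C$, we find
$$\|X\|_{S_q}/C\le\Psi^{1/q}+\Psi^{1/p}\le1+2\Psi^{1/p}.$$
The right side has universally bounded $L^p$ norm, which proves (1.3). Letting $q\to\infty$ gives the case $q=\infty$.

For general entries, let $X'$ be an independent copy of $X$. Every seminorm $N$ satisfies
$$\|N(X-\mathbb EX)\|_p\le\|N(X-X')\|_p\le2\|N(X)\|_p.$$
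Applying the symmetric case to $X-X'$ bounds $(\mathbb E\|X-\mathbb EX\|_{S_q}^p)^{1/p}$ by a constant times the right side of (1.3). When $q=\infty$, the remaining term $\|\mathbb EX\|\le\sup_{|x|=|y|=1}\mathbb E|\langle x,Xy\rangle|$ is bounded by the last term of (1.3). ∎

**Proof of Corollary 6.** (a) The second inequality is trivial. For the first, we may assume that the bracket is at most $\frac12$. Use (1.4) with $\varphi=\mathbf 1_{(t,\infty)}$, and apply (F1) to indicators.

(b) Necessity is clear. Conversely, suppose that the row and column norms are almost surely bounded, but $X$ is unbounded with probability $\delta>0$. Finitely many rows and columns form a bounded operator. So every corner $(X_{ij})_{i,j>N}$ is also unbounded with probability $\delta$.

Let $t$ be so large that $\mathbb P(\sup_ir_i>t)+\mathbb P(\sup_jc_j>t)\le\delta/(4C)$. Apply (a) to a sufficiently large finite section of the corner. This yields a finite test family, supported beyond $N$, with $\mathbb P(\max_l|\xi_l|>t)\ge\delta/(8C)$. Concatenate such families with disjoint supports along a sequence $t\to\infty$. The resulting test family has $\mathbb P(\sup_l|\xi_l|=\infty)\ge\delta/(8C)$. ∎

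## 5. Proof of Theorem 2

We use one more elementary fact, which needs no independence.

**(F3)** Let $\zeta_l\ge0$ be finitely many variables with $\mathbb E\zeta_l\le1$. Suppose that for each $k\ge1$, all but at most $2k^2$ of them satisfy $\|\zeta_l\|_{\operatorname{Log}k}\le1$. Then $\mathbb E\max_l\zeta_l\le C$.

Indeed, order the variables so that $\sup\{p\ge1:\|\zeta_l\|_p\le1\}$ is nondecreasing in $l$. For $l\ge3$ and $k=\lfloor\sqrt{(l-1)/2}\rfloor$ we then have $\|\zeta_l\|_{\operatorname{Log}k}\le1$. So $\mathbb E\zeta_l\mathbf 1_{\{\zeta_l>e^4\}}\le e^4k^{-4}$, which is summable in $l$.

Let $Y$ be an $n\times n$ matrix with independent centered entries. A set of $k$ indices meets the supports of at most $2k$ pairs of a test family. Hence (F3) gives
$$\sup_{\mathcal F}\mathbb E\max_l|\langle x_l,Yy_l\rangle|\lesssim\max_{i,j}\|Y_{ij}\|_2+D(Y). \tag{5.1}$$

**Upper bound in (a).** By (F2),
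$$\mathbb E\|X-\widehat X\|\le\sum_{i,j}\mathbb E|X_{ij}|\mathbf 1_{\{|X_{ij}|>2M\}}\le2M.$$
Theorem 1 and (5.1) give $\mathbb E\|\widehat X\|\lesssim M+D(\widehat X)$.

**Lower bound in (a).** As in [10], we use disjoint sparse test vectors. Normalize so that $\mathbb E\|X\|=\frac1{16}$. Then $M\le\frac18$ and $\mathbb P(\|X\|>1)\le\frac1{16}$. We must show that $D(\widehat X)\le C$. Fix $k$ and put $p=\operatorname{Log}k$.

Lemma 7 gives $\mathbb P(|\langle x,\widehat Xy\rangle|>2m)\le2^{-m}$ for all unit vectors $x,y$. This handles all $k$ below any fixed constant. So we may assume that $p\ge32$ and $(2p+2)k^{1/4}\le k$.

By (F1), the sums $\sum_i\mathbb P(r_i>1)$, $\sum_j\mathbb P(c_j>1)$ and $\sum_l\mathbb P(|\xi_l|>1)$ are at most $1$, the last for every test family. Choose a maximal test family whose vectors have supports of size at most $p$ and whose pairs satisfy
$$\mathbb P(|\xi_l|>1)>k^{-1/4}=e^{-p/4}.$$
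It has at most $k^{1/4}$ pairs. Let $I$ consist of all their supports, together with all $i$ for which $\mathbb P(r_i>1)$ or $\mathbb P(c_i>1)$ exceeds $k^{-1/4}$. Then $\#I\le k$.

By maximality, the dilation of $X_{[n]\setminus I}$ satisfies the hypotheses of Lemma 8, with $\lambda=2M$. Taking $u=(x,y)/\sqrt2$ in its conclusion gives
$$\sup_{|x|,|y|\le1}\Big\|\sum_{i,j\notin I}\widehat X_{ij}x_iy_j\Big\|_p\le C,$$
as required.

**Part (b).** The lower bound is [10, Theorem 4.1]; see also [12, Theorem 1.1]. Write $\sigma=\sigma(X)$ and $D=D(X)$. By Theorem 1 and (5.1), it remains to show that $\mathbb E\max_ir_i\lesssim_\kappa\sigma+D$. The columns are treated in the same way.

We use the comparison of weak and strong moments [8, Theorem 1.1]. For a vector $Z$ with independent, centered, $\kappa$-regular coordinates and $p\ge1$, it gives
$$\|Z\|_p\lesssim_\kappa\mathbb E|Z|+\sup_{|y|\le1}\|\langle Z,y\rangle\|_p. \tag{5.2}$$

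Fix $k\le n$, and let $I$ attain the minimum in the definition of $D$. Since $\sum_i\sum_{j\in I}\mathbb EX_{ij}^2\le k\sigma^2$, all but at most $k+k^2$ indices $i$ satisfy
$$i\notin I\qquad\text{and}\qquad\sum_{j\in I}\mathbb EX_{ij}^2\le\sigma^2/k.$$
For such $i$, (5.2) bounds the $L^{\operatorname{Log}k}$ norm of $(X_{ij})_{j\notin I}$ by $C_\kappa(\sigma+D)$. With $p=\max(2,\operatorname{Log}k)$, regularity gives
$$\|(X_{ij})_{j\in I}\|_p\le\Big(\sum_{j\in I}\|X_{ij}\|_p^2\Big)^{1/2}\le p^{\log_2\kappa}\,\sigma/\sqrt k\lesssim_\kappa\sigma.$$
Thus $\|r_i\|_{\operatorname{Log}k}\lesssim_\kappa\sigma+D$ for all but at most $2k^2$ rows, and (F3) finishes the proof. ∎

## 6. Proof of Theorem 3

In this section $\|\cdot\|$ means $\|\cdot\|_{\alpha,\beta}$, and constants may depend on $\alpha$ and $\beta$. For a deterministic matrix $A$, write $X_A=(a_{ij}\varepsilon_{ij})$ and
$$L(A)=\max_i|(a_{ij})_j|_{\beta^*}+\max_j|(a_{ij})_i|_{\alpha^*},\qquad\mathcal R_p(A)=\sup_{|x|_\alpha,|y|_\beta\le1}\|\langle x,X_Ay\rangle\|_p.$$
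Replacing entries by zero increases neither quantity. Hypercontractivity of Rademacher sums gives $\mathcal R_{2p}\lesssim\mathcal R_p$. The norm of a block diagonal matrix is the largest norm of its blocks, because $\alpha,\beta\le2$.

If $\alpha=1$ or $\beta=1$, then $\|X_A\|$ is deterministic and equals one of the two terms of $L(A)$, so the theorem is immediate. The case $\alpha=\beta=2$ is Theorem 2(a). After transposing, we may therefore assume that $1<\alpha<2$ and $1<\beta\le2$. Put $h=\max(\alpha^*,\beta^*)$.

We use two published results. The main theorem of [9] states that $\mathbb E\|(a_{ij}g_{ij})\|\asymp L(A)+\mathbb E\max_{i,j}|a_{ij}g_{ij}|$ for independent standard Gaussians $g_{ij}$. By contraction,
$$\mathbb E\|X_A\|\lesssim L(A)+\mathbb E\max_{i,j}|a_{ij}g_{ij}|. \tag{6.1}$$
The moment bound for vector-valued Rademacher sums of Dilworth and Montgomery-Smith [4] gives, for $p\ge1$,
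$$(\mathbb E\|X_A\|^p)^{1/p}\lesssim\mathbb E\|X_A\|+\mathcal R_p(A). \tag{6.2}$$

### 6.1. Localization

**Lemma 10.** Let $B$ have entries of modulus at most $1$, with at most $d$ nonzero entries in each row and column, where $d\ge2$. Regard its support as a bipartite graph on the rows and columns. Let $B^{(v)}$ be the restriction of $B$ to the ball of radius $C\log d$ about the vertex $v$. Then
$$\|B\|\le\max\big(1,\ 4\max_v\|B^{(v)}\|\big).$$

*Proof.* Suppose that $\lambda=\|B\|>1$, and choose $x,y$ with $|x|_\alpha=|y|_\beta=1$ and $\langle x,By\rangle=\lambda$. Equality in Hölder's inequality gives
$$x_i(By)_i=\lambda|x_i|^\alpha,\qquad y_j(B^Tx)_j=\lambda|y_j|^\beta. \tag{6.3}$$
Give row $i$ the mass $|x_i|^\alpha$ and column $j$ the mass $|y_j|^\beta$. The total mass is $2$. Since
$$1<\lambda\le d\,|x|_2|y|_2\le d\,|x|_\infty^{1-\alpha/2},$$
some row $v$ has mass at least $d^{-2\alpha/(2-\alpha)}$.

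Let $V_s$ be the ball of radius $s$ about $v$. The mass of $V_s$ can double only $O(\log d)$ times. So for some $s$ with $s+1\le C\log d$, the mass of $V_{s+1}$ is at most twice that of $V_s$.

Either the rows or the columns of $V_s$ carry at least half of its mass. Suppose the rows do, and call their mass $m\in(0,1]$. Summing the first identity of (6.3) over these rows gives
$$\lambda m=\langle x\mathbf 1_{V_s},B(y\mathbf 1_{V_{s+1}})\rangle\le\|B^{(v)}\|\,m^{1/\alpha}(4m)^{1/\beta}\le4m\|B^{(v)}\|.$$
For columns, use the second identity in the same way. ∎

**Proposition 11.** If $A$ is $n\times n$ and $p\ge\operatorname{Log}n$, then $(\mathbb E\|X_A\|^p)^{1/p}\lesssim L(A)+\mathcal R_p(A)$.

*Proof.* Normalize the right side to $1$. Let $f(N)$ be the maximum of $\mathbb E\|X_B\|$ over the matrices $B$ that are obtained from $A$ by replacing entries by zero and have at most $N$ nonzero rows and $N$ nonzero columns. By (6.2), it suffices to show that $f(n)\lesssim1$. We claim that
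$$f(N)\lesssim1+f\big(\exp(C(\operatorname{Log}\operatorname{Log}N)^2)\big). \tag{6.4}$$

We may assume $N\le n$. As in [6], we first split off the small entries of $B$. By (6.1), those of modulus at most $(\operatorname{Log}N)^{-1/2}$ contribute $O(1)$.

The remaining matrix has at most $d=\max(2,(\operatorname{Log}N)^{h/2})$ nonzero entries in each row and column, so Lemma 10 applies. There are at most $2N$ relevant balls, and they do not depend on the signs. Each has at most $N'=\exp(C(\operatorname{Log}\operatorname{Log}N)^2)$ vertices. By (6.2), the norm of the restriction to each ball is $O(f(N')+1)$ in $L^p$. Since $(2N)^{1/p}\le2e$, the same bound holds for the expected maximum over the balls. This proves (6.4).

Apply (6.4) twice, starting from $n\le e^p$. We obtain
$$f(n)\lesssim1+f(N_2),\qquad N_2\le\exp\big(C(\operatorname{Log}\operatorname{Log}p)^2\big).$$
If $p$ exceeds a suitable constant, then $N_2^2\le p$. A matrix $B$ with at most $p$ nonzero entries takes each sign pattern with probability at least $2^{-p}$. Hence $\|X_B\|\le\|(|b_{ij}|)\|\le2\mathcal R_p(B)\le2$, and $f(N_2)\le2$. For the remaining bounded values of $p$, summing over rows gives $f(N_2)\le N_2L(A)\lesssim1$. ∎

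### 6.2. The upper bound

Normalize so that $L(A)+D_{\alpha,\beta}(X_A)=1$. Let $I_k$ attain the minimum in the definition of $D_{\alpha,\beta}$, and put
$$\theta_i=\frac1n+\sum_{m\ge0:\ 2^m\le n}4^{-m}\mathbf 1_{\{i\in I_{2^m}\}}.$$
Then $\sum_i\theta_i\le3$.

Suppose that $p\ge32$ and $\theta_i<e^{-p}$ on a nonempty set $I$. With $m=\lfloor p/2\rfloor$, we have $2^m\le n$, $I\cap I_{2^m}=\emptyset$ and $\operatorname{Log}2^m\ge p/4$. Hence
$$\mathcal R_{5p}(A_I)\lesssim\mathcal R_{p/4}(A_I)\le1. \tag{6.5}$$

Now repeat the decomposition of Proposition 9 with $S_{ij}=|a_{ij}|^h+|a_{ji}|^h$, whose row sums are at most $K=2$. This gives $\eta\ge\theta$ with $\sum_i\eta_i\le6$ and $S\eta\le4\eta$. There are $O(1)$ indices with $\eta_i\ge e^{-32}$, and their rows and columns contribute $O(1)$ to the norm. Decompose the rest as in (3.5).

With $p=2^l$, the set $E_l\cup E_{l+1}$ has at most $6e^{4p}\le e^{5p}$ elements. By (6.5) and Proposition 11, the norm of the $l$th block of each direct sum is $O(1)$ in $L^{2^l}$. By (F3), each of the three direct sums has expected norm $O(1)$.

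A pair $(i,j)\in E_l\times E_{l'}$ with $l'\ge l+2$ satisfies
$$S_{ij}\le4\eta_j/\eta_i\le4\eta_j^{1/2}\le4(\eta_i\eta_j)^{1/4}.$$
Hence $\sum|a_{ij}|^{4h}\lesssim1$, where the sum runs over these pairs and their transposes. It follows that $\mathbb E\max|a_{ij}g_{ij}|\lesssim1$ over the same set. By (6.1), these remaining entries also contribute $O(1)$.

### 6.3. The lower bound

Normalize so that $\mathbb E\|X_A\|=\frac1{16}$. Then $L(A)\le\frac18$. Fix $k$ and put $p=\operatorname{Log}k$. Khintchine's inequality gives $\mathcal R_p(A)\le\sqrt p$, so we may assume that $p\ge32$ and $2p^2k^{1/4}\le k$.

Choose a maximal family of pairs $(x_l,y_l)$ with the following properties:

- $|x_l|_\alpha\le1$ and $|y_l|_\beta\le1$;
- the supports have size at most $p^2$ and are disjoint as in a test family;
- $\mathbb P(|\langle x_l,X_Ay_l\rangle|>1)>k^{-1/4}$.

By (F1) there are at most $k^{1/4}$ pairs. So the union $I$ of their supports has at most $k$ elements.

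Let $x,y$ be supported outside $I$, with $|x|_\alpha,|y|_\beta\le1$. Let $x',y'$ retain their coordinates of modulus greater than $1/p$. These vectors have supports of size at most $p^2$. By maximality and Lemma 7, $\|\langle x',X_Ay'\rangle\|_p\le C$. Moreover,
$$\sum_{i,j}a_{ij}^2(x_i-x_i')^2y_j^2\le\frac{L(A)}p\sum_jy_j^2\sum_i|a_{ij}x_i|\le\frac{L(A)^2}p.$$
Khintchine's inequality gives $\|\langle x-x',X_Ay\rangle\|_p\le L(A)$. In the same way, $\|\langle x',X_A(y-y')\rangle\|_p\le L(A)$. Thus $\mathcal R_p(A_{[n]\setminus I})\le C$, and so $D_{\alpha,\beta}(X_A)\le C$. This completes the proof of Theorem 3. ∎
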